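# Inverse conductivity problem on arbitrary smooth manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract**

Let $X$ be a connected manifold of dimension $n\ge 2$ with a smooth anisotropic conductivity, accessible along a piece $\Gamma$ of its boundary. Nothing is assumed about compactness, completeness, topological type or ellipticity at infinity. We determine all pairs of such conductors with the same Dirichlet-to-Neumann mapping on $\Gamma$: they differ by a change of variables and by the deletion of removable sets. The boundary condition at infinity is determined too. For $n\ge3$ it follows that the data determine the metric completion of an arbitrary Riemannian manifold. For $n=2$ we obtain the determination of a Riemann surface of arbitrary, possibly infinite, genus together with its conductivity.

## 0. Introduction

*0.1. Inverse conductivity problem.*

By a *conductor* we mean a connected smooth manifold $X$ of dimension $n\ge2$, with non-empty boundary $\Gamma$ and a smooth conductivity $\sigma$. In a chart $\sigma$ is a positive symmetric matrix, and it transforms so that the energy
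$$Q(u)=\int\sigma^{ik}\,\partial_iu\,\partial_ku\,dx$$
is invariant. Potentials satisfy $\operatorname{div}(\sigma\nabla u)=0$. For $n\ge3$ there is a unique Riemannian metric $g$ with $\sigma=\sqrt{\det g}\,g^{-1}$.

Only the accessible boundary belongs to $X$. The inaccessible boundary of a body, its ends and the singular points of its conductivity are all "at infinity".

Let $\mathcal D$ be the Hilbert space, with norm $Q^{1/2}$, of real functions in $H^1_{loc}(X)$ which have finite energy and vanish on $\Gamma$. A *condition at infinity* is a closed subspace $\mathcal F\subset\mathcal D$ which contains $C_c^\infty(X\setminus\Gamma)$ and satisfies
$$u\in\mathcal F,\quad v\in\mathcal D,\quad |v|\le|u|\quad\Longrightarrow\quad v\in\mathcal F.\tag{0.1}$$
The conductor is *grounded* if $\mathcal F$ is the closure of $C_c^\infty(X\setminus\Gamma)$, and *insulated* if $\mathcal F=\mathcal D$. Mixed conditions are also allowed.

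For $f\in C_c^\infty(\Gamma)$ take an extension $\psi\in C_c^\infty(X)$, and let $u^f$ minimize $Q$ on $\psi+\mathcal F$. The Dirichlet-to-Neumann mapping $\Lambda$ sends $f$ to the current of $u^f$ through $\Gamma$. The problem, which goes back to Calderón [C], is to say exactly what $\Lambda$ determines about $(X,\sigma,\mathcal F)$.

For compact bodies with smooth coefficients the answer is known.

- On bordered Riemann surfaces the recovery of $\sigma$ was first studied by Henkin and Michel [HM]. Their statements were corrected and extended in [HN]; see also [HS] and, for partial data, [GT].
- For $n\ge3$ the real-analytic case is due to Lee and Uhlmann [LeU] and to Lassas and Uhlmann [LU]. The smooth case was solved recently in [O1], and was extended to unknown compact manifolds and magnetic operators in [CFKU].

Without compactness, uniqueness can fail. Lassas, Taylor and Uhlmann [LTU] proved it for complete real-analytic manifolds with $n\ge3$, and gave counterexamples for surfaces. Greenleaf, Lassas and Uhlmann [GLU] found degenerate counterexamples for $n\ge3$, now known as invisibility cloaks. These examples are made by deleting a very small set and changing variables. We prove that every counterexample is made in this way.

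*0.2. Main results.*

A closed set $Z\subset X$, disjoint from $\Gamma$, will be called *removable* if it has measure zero and the following holds: for every open $V\subset X\setminus\Gamma$, every bounded function of finite energy in $H^1_{loc}(V\setminus Z)$ belongs to $H^1_{loc}(V)$.

Closed sets of zero $(n-1)$-dimensional measure, in particular closed polar sets, are removable. Testing with indicator functions shows that a removable set does not disconnect any domain.

**Theorem.** *Let $(X_j,\sigma_j,\mathcal F_j)$, $j=1,2$, be conductors with the same boundary $\Gamma$ and with arbitrary conditions at infinity.*

**I.** *We have $\Lambda_1=\Lambda_2$ if and only if there are removable sets $Z_j\subset X_j$ and a diffeomorphism*
$$\Phi:X_1\setminus Z_1\to X_2\setminus Z_2,\qquad \Phi|_\Gamma=\mathrm{id},$$
*which carries $\sigma_1$ to $\sigma_2$ and $\mathcal F_1$ onto $\mathcal F_2$.*

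**II.** *Suppose $\Lambda_1=\Lambda_2$.*

**II$_a$.** *If both conductors are grounded, then $Z_1$ and $Z_2$ can be taken polar.*

**II$_b$.** *If $n\ge3$, then $\Phi$ extends to an isometry between the metric completions of $(X_1,g_1)$ and $(X_2,g_2)$.*

**II$_c$.** *If $X_1,X_2$ are bordered Riemann surfaces of any topological type, with equations $d(\sigma_jd^cU)=0$, then $\Phi$ is holomorphic or antiholomorphic, and $\sigma_1=\sigma_2\circ\Phi$.*

**Corollary.** *For $n\ge3$, measurements on one smooth boundary patch, disjoint from the singular sets below, determine:*

1. *any connected complete smooth Riemannian manifold with boundary, up to isometry;*
2. *any metric space which is the completion of its connected smooth part, up to isometry (for example, a Riemannian orbifold or a piecewise flat manifold);*
3. *any bounded, uniformly elliptic conductivity in a bounded Lipschitz domain which is smooth off a closed set of zero $(n-1)$-dimensional measure, up to a bi-Lipschitz change of variables.*

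In each case one applies II$_b$ to the smooth interior part together with the patch. In the third case $\mathcal F=H_0^1$.

*Remarks*

Statement 1 removes analyticity from the theorem of [LTU].

The proof has a local part (§§1–3) and a global part (§4). The local part follows the scheme of [O1]. The mixed kernel, the transfer of solutions across shrinking spheres, the comparison of degree raising and lowering operators, and the bootstrap are all due to that paper; compare also [CFKU]. Their local theorems for metrics are stated for $n\ge3$ and for Green kernels of Dirichlet problems. We need arbitrary fundamental solutions and $n\ge2$, so we give a complete proof.

The main new step is Proposition 4.2. The local identification of the two conductors may stop at an interior point of $X_1$, because its image escapes to infinity in $X_2$. Proposition 4.2 shows that the unidentified set is removable.

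We do not treat general coefficients of low regularity, such as Lipschitz metrics. For bounded measurable conductivities uniqueness is false when $n=3$ [O2].

## §1. Mixed kernel. Extension away from the diagonal

Let $P_1,P_2$ be second order elliptic operators with smooth real coefficients. A *joint solution* is a function $K(x,y)$ annihilated by $P_1$ in $x$ and by $P_2$ in $y$. Since $P_1+P_2$ is elliptic, joint solutions are smooth and have the unique continuation property.

A *fundamental solution* of $P$ will mean a symmetric kernel $G$ with $P_xG=-\delta_y$. Locally it differs from the Dirichlet Green function of a ball by a smooth function.

Consider a family of operators $P_j=\operatorname{div}\sigma_j\nabla$ depending on $\delta\to0$. They are defined on balls which exhaust $\mathbb R^n$, and $\sigma_j\to I$ in $C^\infty_{loc}$. Put $H^\delta=B(-e_n/\delta,1/\delta)$. Let $G_j$ be fundamental solutions, bounded uniformly in $\delta$ on compact sets off the diagonal. Suppose that
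$$\sigma_1=\sigma_2\ \text{ on }H^\delta,\qquad G_1=G_2\ \text{ on }H^\delta\times H^\delta .$$
The *mixed kernel* is defined by $K=G_1$ for $y\in H^\delta$ and $K=G_2$ for $x\in H^\delta$. It is a joint solution on this "cross", off the diagonal.

**Proposition 1.1** (Initial extension). *Let $L\subset\{x\ne y\}$ be compact. For small $\delta$ there is a joint solution near $L$, again denoted by $K$, which agrees with $K$ on the cross. Moreover $K-G_1\to0$ on $L$, with all derivatives, as $\delta\to0$.*

Let $P$ have the principal part of $\Delta_g$. We call $\varphi$ a *Carleman weight* for $P$ on a compact set if $d\varphi\neq0$ there and $\operatorname{Hess}_g\varphi$ has positive trace on every two-plane containing $\nabla\varphi$. If this holds on $\overline\Omega$, Hörmander's theorem ([Hö], Theorem 8.3.1) gives
$$\|e^{\tau\varphi}u\|_{L^2}\le C\|e^{\tau\varphi}Pu\|_{L^2},\qquad u\in C_c^\infty(\Omega),\quad\tau\ge\tau_0.\tag{1.1}$$
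The constants are stable under small smooth perturbations of $P$. If $\omega$ has no critical points, then $e^{-\lambda\omega}$ is a Carleman weight for large $\lambda$.

**Lemma 1.1.** *Let $\varphi_j$ be Carleman weights for $P_j$ on $\overline\Omega_j$, and put $\varphi=\varphi_1(x)+\varphi_2(y)$. Let $\psi_j\in C_c^\infty(\Omega_j)$ be equal to $1$ on open sets $\omega_j$. Let $U\in C^\infty(\overline\Omega_1\times\overline\Omega_2)$, and suppose that $\varphi\le\alpha$ on the two sets*
$$\operatorname{supp}P_2U\cap\{x\in\operatorname{supp}d\psi_1\},\qquad \operatorname{supp}P_1U\cap\{y\in\operatorname{supp}d\psi_2\}.$$
*Then there is a joint solution $\tilde U$ on $(\omega_1\times\omega_2)\cap\{\varphi>\alpha\}$, bounded on compact subsets by $C\|U\|_{C^3}$, with the following properties.*

a) *If $\omega$ is open and $P_1U=0$ on $\Omega_1\times\omega$, then $\tilde U=U$ for $y\in\omega$.*

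b) *If $\varphi\le\beta$ on $\operatorname{supp}P_1U$, then $\tilde U=U$ where $\varphi>\beta$.*

*Proof.* By (1.1), $P_j$ has a left inverse $L_j^\tau$ on compactly supported functions, of norm at most $C$ in $L^2(\Omega_j,e^{2\tau\varphi_j})$. Put $\Pi_j^\tau=L_j^\tau[P_j,\psi_j]$. Then
$$\psi_j=\Pi_j^\tau+L_j^\tau\psi_jP_j.\tag{1.2}$$
Operators acting in different variables commute, so
$$\Pi_1^\tau\psi_2U=\Pi_1^\tau\Pi_2^{\tau'}U+L_1^\tau L_2^{\tau'}\psi_2[P_1,\psi_1]P_2U .$$
The function $[P_1,\psi_1]P_2U$ is supported in $\{\varphi\le\alpha\}$. For $|\tau-\tau'|\le1$ the last term is therefore $O(e^{-\eta\tau}\|U\|_{C^3})$ in $L^2(\{\varphi>\alpha+\eta\})$. The same bound holds for $\Pi_2^{\tau'}\psi_1U-\Pi_1^\tau\Pi_2^{\tau'}U$.

Hence, as $\tau\to\infty$ through integers, $\Pi_1^\tau\psi_2U$ and $\Pi_2^\tau\psi_1U$ converge on $\{\varphi>\alpha\}$ to a common limit $\tilde U$. For $y\in\omega_2$ we have
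$$P_2\Pi_1^\tau\psi_2U=L_1^\tau[P_1,\psi_1]P_2U\to0\quad\text{on }\{\varphi>\alpha\}.$$
Thus $P_2\tilde U=0$, and symmetrically $P_1\tilde U=0$. Elliptic regularity gives the bound. Properties a) and b) follow from (1.2) with $j=1$.

**Lemma 1.2.** *Let $\varphi_j:A_j\to[0,1]$ be Carleman weights on compact domains, taking only the values $0$ and $1$ on the boundary. Let $K$ be a joint solution near*
$$(\{\varphi_1=1\}\times A_2)\cup(A_1\times\{\varphi_2=1\}).$$
*Then for every small $\eta>0$ there is a joint solution on*
$$\{\eta<\varphi_j<1-\eta,\ \ \varphi_1+\varphi_2>1+\eta\}$$
*which equals $K$ where $\varphi_2>1-2\eta$, with bounds as in Lemma 1.1.*

*Proof.* Multiply $K$ by a cut-off function equal to $1$ where $\max\varphi_j\ge1-2\eta$. Apply Lemma 1.1 with $\omega_j=\{\eta<\varphi_j<1-\eta\}$ and $\alpha=1+\eta$.

*Proof of Proposition 1.1*

Each assertion below holds on any given compact subset for small $\delta$, with bounds independent of $\delta$.

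*Step 1.* Let $x_1\ne0$. Choose a diffeomorphic image $A_1$ of a spherical shell which contains $x_1$ in its interior, avoids $0$, and has its inner boundary in $\{x_n<0\}$. Take
$$A_2=\{r'\le|y+re_n|\le2r\},$$
with $r$ small and $r'<r$. On both shells use exponential weights, normalized to be $1$ on the inner boundary and $0$ on the outer one.

As $r'\to r$ we have $\varphi_2(0)\to1$. So Lemma 1.2 extends $K$ to a neighbourhood of $(x_1,0)$. By unique continuation in $y$, these extensions agree with $G_1$ for $y\in H^\delta$, and with each other. By compactness and dilation there is $\theta\in(0,1/8)$ such that, for every $R$, $K$ extends near
$$\{R/2\le|x|\le2R\}\times\{|y|\le2\theta R\}.$$

*Step 2.* Let $c$ be a point with $c_n<0$, let $0<r'<r<|c_n|$, and let $R$ be large. On the shells $r\le|x-c|\le R$ and $r'\le|y-c|\le\theta R$ consider the functions
$$\frac{\log(|x-c|/r)}{\log(R/r)},\qquad 1-\frac{\log(|y-c|/r')}{\log(\theta R/r')}.$$
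Their Euclidean Hessians have trace zero on planes containing the gradient. Compose them with a strictly convex increasing function close to the identity and fixing $0$ and $1$. The results are Carleman weights, and by Step 1 Lemma 1.2 applies.

Now take $r$ small, $r'/r$ close to $1$ and $R$ large. This extends $K$ to any compact subset of
$$W_c=\{|y-c|<|x-c|\}.$$
The slices of the domain of extension in $y$ are balls centred at $c$, so the extension agrees with $K$ on the cross. Symmetrically, $K$ extends to compact subsets of $W_c'=\{|x-c|<|y-c|\}$.

*Step 3.* The sets $W_c$, $W_c'$ cover $\{x\ne y\}$. Every point in the intersection of two of them can be joined, inside this intersection, to the set $\{x_n<0\}\cup\{y_n<0\}$:

- In $W_c\cap W_{c'}$ move $y$ downwards. In $W'_c\cap W'_{c'}$ move $x$ downwards.
- Membership in $W_c\cap W'_{c'}$ depends only on the oriented bisecting hyperplane of $x,y$, and this hyperplane separates $c$ from $c'$. Keeping it fixed, move $x$ and $y$ close to the point where it meets the segment $[c,c']$.

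So finitely many of the extensions patch together near $L$.

Finally, any limit of $K-G_1$ is harmonic in each variable and vanishes for $y_n<0$. Hence it is zero. Proposition 1.1 is proved.

## §2. An estimate on the sphere bundle

Let $Y\subset\mathbb R^n$ be a ball, and let $g$ be a metric on $\overline Y$ with $\det g=1$, close to the Euclidean metric in $C^\infty$. An orthonormal frame identifies the unit sphere bundle with $Y\times S$, where $S=\{|z|=1\}$. We write $\nabla_i$ for the horizontal Levi-Civita derivatives. Repeated indices are summed.

On $L^2(S)$ we use the following operators.

- $N$ is multiplication by $k$ on the space $\mathcal E_k$ of harmonic polynomials homogeneous of degree $k$.
- $T_i^*$ is $\partial/\partial z_i$, acting on harmonic polynomials.
- $T_i$ is the adjoint of $T_i^*$.

These are parallel pseudodifferential operators of order one, and
$$T_iT_i=0,\qquad [N,T_i]=T_i .$$

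Let $\ell\ge1$ be a function on $Y$ with
$$\operatorname{Hess}_g\ell\ge g/4,\qquad|\partial^\alpha\ell|\le C_\alpha\ell^{|\alpha|+1}.\tag{2.1}$$
Put $\rho=e^{-\ell}$, $\ell_i=\nabla_i\ell$, and
$$A=T_i(\nabla_i-\ell_iN),\qquad A^\sharp=-T_i^*(\nabla_i+\ell_iN).$$

Consider operators $F=F_i\partial_{y_i}+F'$, where $F_i(y)$ and $F'(y)$ are real pseudodifferential operators on $S$ of orders $1$ and $2$. We say that $F$ has *size* $m$ if the seminorms of $F_i$, $F'$ and of their first $y$-derivatives are $O(m\,\ell^C)$. For example, $A$ has size $1$.

**Proposition 2.1** (Coercivity). *Let $R=A+R_0+R_1$. Suppose that $R_1$ has size $\rho^{1/2}$, and that $R_0=\partial_{y_i}a^{ij}(y)\partial_{y_j}$ with $a$ real, symmetric and $|a|+|\partial a|\le C\rho\ell^C$. If $\sup\rho$ is small enough, then*
$$\|\nu\|_{L^2}\le C\|R\nu\|_{L^2},\qquad\nu\in C_c^\infty(Y\times S).$$
*The constant and the required smallness depend only on the constants in the hypotheses.*

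Put $e(\nu)=\|\partial_y\nu\|^2_{H^{1/2}(S)}+\|\nu\|^2_{H^{3/2}(S)}$.

The next lemma is a Weitzenböck inequality for the raising operator of Guillemin and Kazhdan [GK]. The operator $B$ in its proof is Gauduchon's conformal weight operator [Ga].

**Lemma 2.1.** *For $\nu\in C_c^\infty(Y\times S)$,*
$$\|A\nu\|^2-\|A^\sharp\nu\|^2\ge c\|\nu\|^2+c\int_Y\ell^{-4}e(\nu)\,dy.$$

*Proof.* By orthogonality we may assume that $\nu$ has values in $\mathcal E_k$. For $k=0$ the left side is $n\|\nabla\nu\|^2$, and Poincaré's inequality suffices. Let $k\ge1$ and put $m=2k+n-2$.

*Decomposition of $\mathcal E_k^n$.* Write $p=p_++p_0+p_-$, an orthogonal sum, where

- $p_+=(T_i^*\phi)$ with $\phi\in\mathcal E_{k+1}$;
- $p_-=(T_i\phi)$ with $\phi\in\mathcal E_{k-1}$;
- $z\cdot p_0=\operatorname{div}p_0=0$.

For $\phi\in\mathcal E_{k-1}$ we have $T_i\phi=m\big(z_i\phi-|z|^2\partial_i\phi/(m-2)\big)$, where the last term is absent if $k=1$. From this formula, in degrees $k-1$ and $k$,
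$$|T_ip_i|^2=(m+2)(k+1)|p_+|^2,$$
$$|T_i^*p_i|^2\le m(k+n-1)|p_-|^2\le(m+2)(k+n-2)|p_-|^2.\tag{2.2}$$

Let $J_{ij}=z_i\partial_j-z_j\partial_i$, and define
$$(Bp)_j=J_{ij}p_i=\partial_j(z\cdot p)-p_j-z_j\operatorname{div}p .$$
On the three components $B$ has the eigenvalues $k$, $-1$, $-(k+n-2)$. So $B'=B+\frac{n-2}2$ has the eigenvalues $\frac m2$, $\frac{n-4}2$, $-\frac m2$. Since $m\ge|n-4|$, we get
$$BB'^2\ge\tfrac{m^2}4B.$$
The relation $[J_{il},J_{ij}]=(n-2)J_{jl}$ shows that $BB'$ has the symmetric matrix
$$W_{jl}=-\tfrac12(J_{ij}J_{il}+J_{il}J_{ij}).$$

*The main inequality.* Put
$$q=(\ell_i\nu),\qquad\lambda=2k/m\ge2/n,\qquad p=\nabla\nu-\lambda B'q,$$
and expand $\int_Y\langle Bp,p\rangle$ into three terms.

- After integration by parts, $\int\langle B\nabla\nu,\nabla\nu\rangle$ involves only the commutators $[\nabla_i,\nabla_j]$. Its modulus is at most $Ck^2\sup|\mathrm{Riem}|\,\|\nu\|^2$.
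- The term $\lambda^2\langle BB'^2q,q\rangle$ is nonnegative, because $\langle Bq,q\rangle=0$.
- By (2.1), the cross term is
$$-2\lambda\int\ell_l\langle W_{jl}\nu,\nabla_j\nu\rangle=\lambda\int(\nabla_j\nabla_l\ell)\langle J_{ij}\nu,J_{il}\nu\rangle\ge\tfrac\lambda2k(k+n-2)\|\nu\|^2 .$$

As the curvature is small, we obtain
$$k\|p_+\|^2-\|p_0\|^2-(k+n-2)\|p_-\|^2\ge ck^2\|\nu\|^2.\tag{2.3}$$
In particular $\|p_-\|\le\|p_+\|$.

Now $p_+=(\nabla\nu-kq)_+$ and $p_-=(\nabla\nu+kq)_-$. Hence $A\nu=T_ip_i$ and $A^\sharp\nu=-T_i^*p_i$. From (2.2) and (2.3),
$$\|A\nu\|^2-\|A^\sharp\nu\|^2\ge ck\big(\|p\|^2+k^2\|\nu\|^2\big).$$
It remains to observe that $|\partial_y\nu|\le C(|p|+k\ell^2|\nu|)$.

**Lemma 2.2.** *There is an operator $R^\sharp$ such that*
$$\Big|\,\|R\nu\|^2-\|R^\sharp\nu\|^2-\|A\nu\|^2+\|A^\sharp\nu\|^2\Big|\le C\int_Y\rho^{1/3}e(\nu)\,dy .$$

*Proof.* For $F=A$ and $F=R_1$ put
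$$F^\sharp=-F_i^*\partial_i+F'^*+F''.$$
For $R_1$ take $F''=0$. For $A$ choose $F''$ so as to obtain the operator $A^\sharp$ defined above. It has order one, and its seminorms and those of its derivatives are $O(\ell^C)$. Put $R^\sharp=A^\sharp+R_0+R_1^\sharp$.

*Terms without $R_0$.* These have the form
$$\langle F\nu,\tilde F\nu\rangle-\langle F^\sharp\nu,\tilde F^\sharp\nu\rangle,\qquad\tilde F=R_1,\quad F\in\{A,R_1\}.$$
We show that each is bounded by $C\int\rho^{1/2}\ell^Ce(\nu)$, using that a commutator of scalar pseudodifferential operators loses one order. The contributions of $F''$ are bounded directly. Three parts remain.

- The part with two $y$-derivatives is
$$\langle\tilde F_j^*F_i\partial_i\nu,\partial_j\nu\rangle-\langle F_i\tilde F_j^*\partial_j\nu,\partial_i\nu\rangle.$$
Exchange $\partial_i$ and $\partial_j$ in the second term by integrating by parts. What remains is a commutator of order one between two derivatives of $\nu$, and operators of order two between $\partial_y\nu$ and $\nu$.
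- The parts with one $y$-derivative are $\langle\partial_i\nu,M\nu\rangle$, with $M=F_i^*\tilde F'+F_i\tilde F'^*$ or with $F,\tilde F$ exchanged. The operator $M$ has order three and is symmetric modulo order two. Its symmetric part $M_s$ contributes $-\frac12\langle\nu,(\partial_iM_s)\nu\rangle$.
- The part without $y$-derivatives is $\langle[\tilde F'^*,F']\nu,\nu\rangle$, and the commutator has order three.

*Terms with $R_0$.* Their sum is $2\langle(F-F^\sharp)\nu,R_0\nu\rangle$ with $F=A+R_1$. Here
$$F-F^\sharp=M_i\partial_i+M'-F'',$$
where $M_i$ is symmetric of order one and $M'$ is skew of order two. Integration by parts gives
$$\langle M_i\partial_i\nu,R_0\nu\rangle=\tfrac12\langle\partial_i(a^{jl}M_i)\partial_j\nu,\partial_l\nu\rangle-\langle(\partial_jM_i)\partial_i\nu,a^{jl}\partial_l\nu\rangle,$$
$$\langle M'\nu,R_0\nu\rangle=-\langle(\partial_jM')\nu,a^{jl}\partial_l\nu\rangle,$$
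$$\langle F''\nu,R_0\nu\rangle=-\langle\partial_j(F''\nu),a^{jl}\partial_l\nu\rangle .$$
All three are bounded by $C\int\rho\ell^Ce(\nu)$.

*Proof of Proposition 2.1*

If $\sup\rho$ is small, then $C\rho^{1/3}\le c\ell^{-4}$. Lemmas 2.1 and 2.2 then give $\|R\nu\|^2\ge c\|\nu\|^2$. Proposition 2.1 is proved.

## §3. Local continuation of the equality $\sigma_1=\sigma_2$

**Proposition 3.1** (Local continuation). *Let $\sigma_1,\sigma_2$ be smooth conductivities in a ball $V\subset\mathbb R^n$, $n\ge2$. Suppose that the coordinate functions solve both equations. Let $G_1,G_2$ be any fundamental solutions. If $H\Subset V$ is a ball and*
$$\sigma_1=\sigma_2\ \text{ on }H,\qquad G_1=G_2\ \text{ on }H\times H,$$
*then $\sigma_1=\sigma_2$ near each point of $\partial H$.*

*Normalization.* Put the given point at $0$. A linear change of variables and a common constant factor give $\sigma_j(0)=I$. Replace $H$ by a smaller ball with $0$ on its boundary, rotate, and dilate so that this ball becomes $H^\delta$.

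The rescaled fundamental solutions are locally uniformly bounded off the diagonal, by the standard form of their singularity. For $n=2$ one must first subtract a common constant. So we are in the situation of Proposition 1.1.

Let $D=\overline{B(e_n,1)}$. Let $\mu$ be a Möbius transformation which fixes $0$ and maps the exterior of $D$ onto $B(-e_n,1)\subset H^\delta$. Fix $b<1/20$ such that $\mu$ is regular on $B(0,20b)$, and pull everything back by $\mu$. The conductivities now converge to a scalar one.

Put $\kappa=(\det\sigma_1)^{-1/(2n)}$. Replace $P_j$ by $\kappa P_j\kappa$, and divide the kernels by $\kappa(x)\kappa(y)$. Then
$$P_1=\Delta_g+q,\qquad\det g=1,$$
where $g\to I$ and $q$ is bounded in $C^\infty$.

Finally, multiply $P_2$ by a positive function so that
$$P_2-P_1=h^{ij}\nabla_i\nabla_j+h^i\nabla_i+h^0,\qquad\operatorname{tr}_g(h^{ij})=0.\tag{3.1}$$
We write $h$ for the collection of all these coefficients. It vanishes off $D$, and it tends to $0$ in $C^\infty$ as $\delta\to0$.

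The functions $v_0=1/\kappa$ and $v_i=\mu^i/\kappa$ solve both equations. Their 1-jets form a basis at every point, uniformly in $\delta$.

*The radii.* Put $Y=B(0,6b)$ and $t=y_n-|y|^2/4$. On $D$ we have $t\ge|y|^2/4$, so
$$Y_0=D\cap\{t\le2b^2\}\subset B(0,3b).$$
For $s\ge0$ and small $\varepsilon>0$ put
$$\ell=\log\frac1\varepsilon-t+\int_0^se^{-\lambda(t-b^2)}\,d\lambda,\qquad\rho=\rho_s=e^{-\ell}\le2\varepsilon .$$

Conditions (2.1) hold uniformly in $s$ and $\varepsilon$. The first holds because $\ell$ is a convex function of $t$ with derivative at most $-1$, and $\operatorname{Hess}_gt\le-g/4$. For the second, let $I$ denote the integral. Considering separately $t-b^2\ge1/s$ and $t-b^2<1/s$, we get $|\partial_t^jI|\le C_j(1+I)^{j+1}$.

Put $\varepsilon_1=\varepsilon e^{-1-1/b^2}$. We have $\rho_s\ge\varepsilon_1$ where $t\ge2b^2$, and everywhere on $Y$ if $s=0$. Where $t<b^2$ we have $\rho_s\to0$ as $s\to\infty$.

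We choose first $\varepsilon$ small, and then $\delta$ small depending on $\varepsilon$. The constants $C$ below do not depend on $\varepsilon$, $\delta$ or $s$.

Let $d$ be the distance of $g$. By Proposition 1.1, $K$ is defined for $y\in Y$ and $\varepsilon_1/4<d(x,y)<b$. Consider the statement

> $(*)_s$: $K$ extends as a joint solution to $\{y\in Y,\ \rho_s(y)/2<d(x,y)<b\}$, and $|h|+|\nabla h|\le\rho_s^{3/2}$ on $Y$.

It is true for $s=0$. By continuation in $x$, such extensions are unique and equal $G_1$ for $y\notin D$.

*The transfer of solutions.* Assume $(*)_s$. If $P_1u=0$ near the closed geodesic ball with centre $y$ and radius $\rho(y)$, put
$$\mathcal Tu(y)=\int_{d(x,y)=\rho(y)}(K\,\partial_ru-u\,\partial_rK)\,dS=\int_S\nu(y,z)\,u\big(\exp_y\rho(y)z\big)\,dz .$$
The smooth density $\nu$ is obtained by transposing the Dirichlet-to-Neumann operator of the ball.

By Green's formula the sphere can be kept fixed while $y$ varies slightly. Hence $P_2\mathcal Tu=0$. Also $\mathcal Tu=u$ off $D$. By unique continuation, $\mathcal Tv_i=v_i$ on $Y$ for $i=0,\dots,n$.

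**Lemma 3.1.** *If $(*)_s$ holds, then $\|\nu\|_{L^2(B(0,4b)\times S)}\le C$.*

*Proof.* Put $w(y,z)=u(\exp_y\rho z)$. In the ball $|z|\le1$ it solves an equation whose coefficients are smooth in $(y,\rho,z)$, down to $\rho=0$, and differ from those of $\Delta_z$ by $O(\rho^2)$. So the Dirichlet-to-Neumann operator of this equation is $N$ plus $\rho^2$ times a smooth family of pseudodifferential operators of order one.

By the Jacobi equation, the horizontal derivative of $u(\exp_yv)$ is $\partial_{v_i}+O(|v|^2)\partial_v$, with smooth coefficients. Therefore, on $S$,
$$\nabla_iw=(\rho^{-1}T_i^*-\ell_iN+C_i^*)w .$$
Here $C_i$ has order one, and its seminorms and those of its $y$-derivatives are $O(\rho\ell^C)$. Consequently
$$\nabla_i\langle\nu,w\rangle=\langle\hat\nabla_i\nu,w\rangle,\qquad\hat\nabla_i=\rho^{-1}T_i+D_i+C_i,\qquad D_i=\nabla_i-\ell_iN .$$

For fixed $y$ the traces $w(y,\cdot)$ are dense in $L^2(S)$, as one sees by solving Dirichlet problems in slightly larger balls. So $P_2\mathcal Tu=0$ gives $R\nu=0$, where
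$$R=\frac\rho2\Big((\delta^{ij}+h^{ij})\hat\nabla_i\hat\nabla_j+h^i\hat\nabla_i+q+h^0\Big).$$

We have $T_iT_i=0$ and $[D_i,\rho^{-1}T_j]=0$. Hence $R=A+R_0+R_1$, where $a$ is $\rho/2$ times the principal matrix of $P_2$. The largest term of $R_1$ is $h^{ij}T_iT_j/(2\rho)$, which has size $\rho^{1/2}$ by $(*)_s$. All other terms of $R_1$ have size $\rho$.

Take $\chi\in C_c^\infty(Y)$ equal to $1$ on $B(0,4b)$. By Proposition 2.1,
$$\|\chi\nu\|\le C\|[R,\chi]\nu\| .$$
The commutator is an operator of order one in $(y,z)$, with uniform bounds.

Let $\nu^0$ be the Poisson kernel at the centre of the rescaled ball. It is smooth in $(y,\rho,z)$ down to $\rho=0$, so it is uniformly bounded in $C^1(Y\times S)$. On $\operatorname{supp}d\chi$ there are two cases.

- If $y\notin D$, then $\nu=\nu^0$.
- If $y\in D$, then $t\ge4b^2$, so $\rho\ge\varepsilon_1$. By Proposition 1.1, $\nu-\nu^0\to0$ in $C^1$ as $\delta\to0$, uniformly in $s$.

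Thus $\|[R,\chi]\nu\|\le C$.

**Lemma 3.2.** *If $(*)_s$ holds, then $|h|+|\nabla h|\le\frac12\rho_s^{3/2}$ on $Y$.*

*Proof.* Off $Y_0$, either $h=0$ or $\rho\ge\varepsilon_1$. So the bound holds there for small $\delta$.

Let $u$ solve $P_1u=0$ in $B(0,10b)$ with boundary values $(p\circ\mu)/\kappa$, where $p$ runs through a basis of the harmonic polynomials of degree at most $2$. As $\delta\to0$ we have $u-(p\circ\mu)/\kappa\to0$ smoothly. So at each point the 2-jets of these functions form, uniformly, a basis of the jets annihilated by $P_1$.

By the trace condition in (3.1), $h$ is therefore a linear combination, with bounded smooth coefficients, of the functions
$$F=(P_2-P_1)u=P_2(u-\mathcal Tu).$$
These functions are bounded in every $C^m$.

Subtract from $u$ the combination of the $v_i$ which has the same 1-jet at $y$. This gives
$$|u(y)-\mathcal Tu(y)|\le C\rho(y)^2\|\nu(y,\cdot)\|_{L^2(S)} .$$

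Let $y_0\in Y_0$, $r=\rho(y_0)$ and $l=r^{1/(12+2n)}$. By (2.1), $\rho\le2r$ on $B(y_0,l)\subset B(0,4b)$. Convolve $F$ at scale $l$ with a mollifier whose moments of orders $1,\dots,m$ vanish. Integrating by parts and using Lemma 3.1, we get for a large fixed $m$
$$|F(y_0)|+|\nabla F(y_0)|\le C\big(l^m+l^{-3-n/2}r^2\big)\le Cr^{7/4}.$$
Since $r\le2\varepsilon$, the lemma follows for small $\varepsilon$.

**Lemma 3.3.** *If $(*)_s$ holds, then $K$ extends across each point $(x_0,y_0)$ with $y_0\in Y_0$ and $d(x_0,y_0)=\rho_s(y_0)/2$.*

*Proof.* The kernel is known where $\Psi=\log2d(x,y)+\ell(y)$ is positive. We construct Carleman weights whose sum is tangent to $\Psi$.

Use normal coordinates of $g$ at $y_0$. Write $x_0=ra$ with $|a|=1$, and put $v=d\ell(y_0)$, so that $|v|\le C\log^2r$. The partial differentials of $\Psi$ at $(x_0,y_0)$ are
$$\xi_1=a/r,\qquad\xi_2=v-a/r.$$

Let $g_1=g$ and $g_2$ be the principal metrics of $P_1$ and $P_2$. Choose $\varphi_1$ and $\varphi_2$, vanishing at $x_0$ and $y_0$ respectively, such that at these points
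$$d\varphi_j=\xi_j,\qquad\operatorname{Hess}_{g_j}\varphi_j=\xi_j\otimes v+v\otimes\xi_j-\langle\xi_j,v\rangle_{g_j}\,g_j+\theta g_j .$$
Here $\theta>0$ is a small constant. The trace of this Hessian on any plane containing the gradient is $2\theta$. So the $\varphi_j$ are Carleman weights near these points. Put $\varphi=\varphi_1+\varphi_2$.

We claim that $\Psi-\varphi$ has positive definite Hessian on $\ker d\Psi$. A vector of this hyperplane has the form $(\dot y+rw,\dot y)$ with $a\cdot w=-v\cdot\dot y$. Let $w'$ be the part of $w$ orthogonal to $a$, and put
$$u=(a\cdot\dot y)v-(a\cdot v)\dot y .$$
Then $u\perp a$ and $|u|\le|v\wedge\dot y|$.

First compute as if both metrics were Euclidean and $\theta=0$. On this vector,
$$\Psi''=|w|^2-2(a\cdot w)^2+\ell''(\dot y,\dot y),$$
$$\varphi''=2u\cdot w-|v|^2|\dot y|^2+O(r|v||w|^2).$$
Up to the last error, the difference is
$$|w'-u|^2+\big(|v\wedge\dot y|^2-|u|^2\big)+\ell''(\dot y,\dot y)\ \ge\ |w'-u|^2+\tfrac14|\dot y|^2.\tag{3.2}$$

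Now we estimate what was neglected.

- We have $d(x,y)^2=(\delta_{ij}+c_{ij}(x,y))(x-y)^i(x-y)^j$, where $c$ vanishes to second order at $(0,0)$ and is small with $\delta$.
- At $x_0$ we have $g_1-I=O(r^2)$, and the Christoffel symbols of $g_1$ are $r$ times a quantity small with $\delta$.
- At $y_0$, both $g_2-I$ and the Christoffel symbols of $g_2$ are $O(r^{3/2})$, by $(*)_s$.

The total error is thus at most
$$\gamma\,(|\dot y|^2+r^2|w|^2)+Cr|v||w|^2,$$
where $\gamma$ is small with $\theta$, $\delta$ and $\varepsilon$. Since $|w|\le|w'-u|+2|v||\dot y|$, it is absorbed by (3.2). This proves the claim.

For large $\lambda$ the function $\Psi+\lambda\Psi^2-\varphi$ therefore has a nondegenerate minimum at $(x_0,y_0)$. So near this point
$$\varphi\le2\max(\Psi,0)-c\,\big(|x-x_0|^2+|y-y_0|^2\big).$$

Apply Lemma 1.1 with small balls $\Omega_j$ of radius $2r_1$ and $\omega_j$ of radius $r_1$, and with $U=\chi(\Psi/\eta)K$. Here $\chi=0$ near $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. For small $\eta$ we may take $\alpha=-cr_1^2/2$ and $\beta=2\eta$.

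We obtain a joint solution on a ball about $(x_0,y_0)$ which does not depend on $\eta$. It equals $K$ where $\varphi>2\eta$, and for small $\eta$ this set meets the ball. By unique continuation it equals $K$ wherever $\Psi>0$ in the ball.

*Proof of Proposition 3.1*

The radius $\rho_s$ decreases continuously with $s$. So $(*)_s$ passes to increasing limits in $s$.

Suppose that $(*)_s$ holds. By compactness, and by unique continuation in $x$, the extensions given by Lemma 3.3 patch together over a neighbourhood of $Y_0$. For other $y$, either $K=G_1$, or $K$ is already known for $d>\varepsilon_1/4$. Together with Lemma 3.2 this gives $(*)_{s'}$ for all $s'$ slightly larger than $s$.

Hence $(*)_s$ holds for every $s$. Letting $s\to\infty$, we get $h=0$ near $0$.

In the original coordinates this implies $\sigma_2=c\sigma_1$ near $0$, for some function $c$. The coordinate functions are solutions, so $\partial_i\sigma_j^{ik}=0$. Hence $dc=0$, and $c=1$ because $c=1$ on $H$. Proposition 3.1 is proved.

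## §4. Determination of $X$, $\sigma$ and $\mathcal F$ through Dirichlet-to-Neumann data

In Propositions 4.1 and 4.2, $M_1$ and $M_2$ are connected manifolds without boundary, with smooth conductivities $\sigma_j$ and fundamental solutions $G_j$. They have a common domain $E$, with
$$\sigma_1=\sigma_2\ \text{ on }E,\qquad G_1=G_2\ \text{ on }E\times E .$$
As in [LU], [LTU] and [LLS], points will be identified through their Green functions.

**Proposition 4.1** (Maximal continuation). *The identity of $E$ extends to a diffeomorphism $\Phi:O_1\to O_2$ between domains $O_j\subset M_j$ which carries $\sigma_1,G_1$ to $\sigma_2,G_2$, and whose graph is closed in $M_1\times M_2$.*

*Proof.* We use two consequences of unique continuation. Let $E_0\subset M_j$ be a ball.

- The restriction of $G_j(y,\cdot)$ to $E_0$ determines the point $y$.
- If $y\notin\overline E_0$, then the covectors $d_yG_j(y,p)$, $p\in E_0$, span the cotangent space.

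Indeed, otherwise $\delta_y-\delta_{y'}$, or a first derivative of $\delta_y$, would be the image under $P_j$ of a distribution with finite support. But a nonzero image of this kind has order at least two.

*The maximal pair.* Consider pairs $(O,\Phi)$, where $O\supset E$ is a domain in $M_1$ and $\Phi:O\to M_2$ is a local diffeomorphism with $\Phi|_E=\mathrm{id}$ and $\Phi^*\sigma_2=\sigma_1$.

The function $G_2(\Phi x,\Phi x')-G_1(x,x')$ is a joint solution off the submanifold $\{\Phi x=\Phi x'\}$, which has codimension $n\ge2$. It vanishes on $E\times E$, hence everywhere. Comparing singularities, we see that $\Phi$ is injective.

Moreover $\Phi(x)$ is determined by $G_1(x,\cdot)|_E$. So all such pairs are compatible, and there is a largest one, $(O_1,\Phi)$.

*The graph is closed.* Suppose $x_k\to x_*$ in $M_1$ and $\Phi(x_k)\to y_*$ in $M_2$. Take a ball $E_0\Subset E$ whose closure avoids both limit points.

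For $(p_1,\dots,p_n)$ in a dense open subset of $E_0^n$, the functions $G_1(\cdot,p_i)$ are coordinates near $x_*$. Indeed, their Jacobian at $x_*$ is not identically zero and solves an elliptic equation in each $p_i$. The same holds for $G_2(\cdot,p_i)$ near $y_*$.

Choose the $p_i$ so that both hold. These coordinates identify neighbourhoods of $x_*$ and $y_*$, disjoint from $E_0$, with one ball $V$. The set
$$O'=\{x\in V\cap O_1:\ \Phi(x)\in V\}$$
is open and non-empty, and $\Phi$ is the identity on it.

Suppose $O'\ne V$. Then there is a ball $H\subset O'$, with $H\Subset V$, which has a boundary point $x_0\notin O'$. By Proposition 3.1, $\sigma_1=\sigma_2$ on a ball $V_0$ about $x_0$.

By unique continuation, $G_1(\cdot,p)=G_2(\cdot,p)$ on $V_0$ for $p\in E_0$. So $\Phi(x)=x$ on $V_0\cap O_1$, and $\Phi$ extends to $O_1\cup V_0$ by the identity. Maximality gives $x_0\in O'$, a contradiction.

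Thus $O'=V$, and $\Phi(x_*)=y_*$. Proposition 4.1 is proved.

**Proposition 4.2** (Removability). *Suppose that $G_j$ is the reproducing kernel of a Hilbert space $\mathcal H_j$ with norm $Q_j^{1/2}$, such that:*

- *$\mathcal H_j$ contains $C_c^\infty(M_j)$ and is continuously embedded in $H^1_{loc}(M_j)$;*
- *every $v\in H^1_{loc}(M_j)$ of finite energy with $|v|\le|u|$ for some $u\in\mathcal H_j$ belongs to $\mathcal H_j$.*

*Then the sets $Z_j=M_j\setminus O_j$ are removable, and $\Phi$ carries $\mathcal H_1$ onto $\mathcal H_2$.*

*Proof. Step 1. Restrictions.* Let $\mathcal R_j$ be the space of restrictions of $\mathcal H_j$ to $O_j$. The squared norm of an element is the least energy of an extension in $\mathcal H_j$.

The restrictions of the potentials $G_jk$, where $k$ is a smooth density compactly supported in $O_j$, are dense in $\mathcal R_j$. They have squared norm $\langle G_jk,k\rangle$. Since $\Phi$ preserves the kernels, it induces a unitary map $\mathcal R_1\to\mathcal R_2$.

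*Step 2. Transplantation.* Let $v\in H^1_{loc}(O_1)$ have finite energy and vanish outside a compact set $L\subset M_1$. Since the graph of $\Phi$ is closed, $\Phi(L\cap O_1)$ is closed in $M_2$.

Let $\tilde v$ be $v\circ\Phi^{-1}$, extended by zero. It vanishes near $Z_2$. So it belongs to $H^1_{loc}(M_2)$, and its energy is the energy of $v$ on $O_1$.

*Step 3. The set $Z_1$ has measure zero.* Let $\psi\in C_c^\infty(M_1)$. By Step 1, $\psi\circ\Phi^{-1}$ is the restriction of some $u_2\in\mathcal H_2$. Since $|\tilde\psi|\le|u_2|$, we have $\tilde\psi\in\mathcal H_2$. So the least energy of an extension of $\psi\circ\Phi^{-1}$ is the energy of $\psi$ on $O_1$ alone.

By Step 1 again, $\psi|_{O_1}$ has an extension $u_1\in\mathcal H_1$ with no energy on $Z_1$. This means that
$$du_1=\mathbf 1_{O_1}\,d\psi .$$
Applying $d$, we find
$$d\mathbf 1_{O_1}\wedge d\psi=0\qquad\text{for every }\psi\in C_c^\infty(M_1).$$
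Take $\psi$ locally equal to each coordinate in turn. Since $n\ge2$, it follows that $d\mathbf 1_{O_1}=0$. As $M_1$ is connected, $Z_1$ has measure zero.

The same holds for $Z_2$. Thus $\mathcal R_j=\mathcal H_j$, and $\Phi$ carries $\mathcal H_1$ onto $\mathcal H_2$.

*Step 4. Removability.* Let $v\in H^1_{loc}(V\setminus Z_1)$ be bounded and of finite energy, and let $\psi\in C_c^\infty(V)$. Then $|\widetilde{\psi v}|\le C|\tilde\psi|$, so $\widetilde{\psi v}\in\mathcal H_2$. Hence $\psi v\in\mathcal H_1\subset H^1_{loc}(M_1)$.

So $Z_1$ is removable, and likewise $Z_2$. Proposition 4.2 is proved.

**Proposition 4.3** (Reduction to interior data). *Let $\Lambda_1=\Lambda_2$. Every point of $\Gamma$ has a neighbourhood $\Gamma_0\subset\Gamma$ along which a common half-ball $E$ can be attached, so that the manifolds*
$$M_j=(X_j\setminus\Gamma)\cup\Gamma_0\cup E$$
*satisfy the hypotheses of Proposition 4.2, with $\mathcal F_j=\{u\in\mathcal H_j:\ u|_E=0\}$.*

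*Proof.* Compare $u^f$ with the solution of the Dirichlet problem in a small smooth domain adjacent to $\Gamma$. By boundary regularity, $\Lambda_j$ locally determines the full symbol of the Dirichlet-to-Neumann operator of this domain.

For $n\ge3$ this symbol determines the Taylor series of $g_j$ on $\Gamma$ in boundary normal coordinates [LeU].

For $n=2$, extend a coordinate on $\Gamma$ to a complex coordinate which is conformal for $\sigma_j$ to infinite order along $\Gamma$. In this coordinate $\sigma_j$ is scalar to infinite order, and the symbol determines its Taylor series [SU].

In both cases we can attach a half-ball $E$ with flat face $\Gamma_0$, and extend both conductivities smoothly by the same conductivity on $E$.

Let $\mathcal H_j$ consist of the pairs $(u,u')$ such that:

- $u'\in H^1(E)$ vanishes on the curved face;
- $u\in\mathcal F_j+H^1_c(X_j)$;
- the trace of $u$ is that of $u'$ on $\Gamma_0$, and is zero on the rest of $\Gamma$.

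By the Poincaré and trace inequalities this is a Hilbert space for the total energy, continuously embedded in $H^1_{loc}(M_j)$.

Let $v$ have finite energy and be dominated by such a pair. Its traces vanish where required. For a suitable cut-off $\psi\in C_c^\infty(X_j)$, property (0.1) gives $(1-\psi)v\in\mathcal F_j$. Hence $v\in\mathcal H_j$.

The least energy in $X_j$ for a given trace $f$ is $\langle\Lambda_jf,f\rangle$, extended by continuity from $C_c^\infty(\Gamma_0)$. So the restrictions of $\mathcal H_1$ and $\mathcal H_2$ to $E$ coincide and have the same norm. Their reproducing kernels $G_1|_{E\times E}$ and $G_2|_{E\times E}$ are therefore equal. Proposition 4.3 is proved.

*Proof of the Theorem*

**I.** Suppose $\Lambda_1=\Lambda_2$, and apply Propositions 4.1–4.3. Since its graph is closed, $\Phi$ is the identity on $E\cup\Gamma_0$. Its restriction to $X_1$ has all the required properties, except that its domain contains only the part $\Gamma_0$ of $\Gamma$.

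We show that different choices of $\Gamma_0$ give compatible maps. For $f\in C_c^\infty(\Gamma)$, the solutions $u_1^f$ and $u_2^f\circ\Phi$ have the same Cauchy data on $\Gamma_0$. Hence they agree on the connected set $X_1\setminus(\Gamma\cup Z_1)$.

The functions $u_j^f$ separate interior points. Indeed, let $G$ be the reproducing kernel of $\mathcal F_j$. If $u_j^f(y)=u_j^f(y')$ for all $f$, then $G(y,\cdot)-G(y',\cdot)$ has zero Cauchy data on $\Gamma$, and so $y=y'$.

Therefore the maps obtained from different $\Gamma_0$ agree on their common domains, and so do their inverses. Their union is the required diffeomorphism, because a closed subset of a removable set is removable.

Conversely, let $\Phi$ be given. Extend $f$ by a function $\psi\in C_c^\infty(X_1\setminus Z_1)$. Then $\Phi$ maps $\psi+\mathcal F_1$ onto $\psi\circ\Phi^{-1}+\mathcal F_2$ and preserves energy. So $\Lambda_1=\Lambda_2$.

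**II$_a$.** It suffices to treat the map obtained from one $\Gamma_0$. Let $0\le\psi\in C_c^\infty(X_1\setminus\Gamma)$. Since $X_2$ is grounded, $\psi\circ\Phi^{-1}$ is the limit in $\mathcal F_2$ of functions $\chi_k\in C_c^\infty(X_2\setminus\Gamma)$.

The functions $\min(\psi,\chi_k^+\circ\Phi)$ have compact support in $O_1$, because the graph of $\Phi$ is closed. They have bounded energy, and a subsequence tends to $\psi$ almost everywhere. So convex combinations of them tend to $\psi$ in $H^1$.

Taking $\psi=1$ near a compact part of $Z_1$, we see that this part has capacity zero. The same argument applies to $Z_2$.

**II$_b$.** Consider the intrinsic distance in $X_j\setminus Z_j$ from a fixed point, truncated at any height. It is bounded and its gradient has length at most $1$. By removability it belongs to $H^1_{loc}(X_j)$, so it is 1-Lipschitz on $X_j$.

Thus the intrinsic distance of the dense subset $X_j\setminus Z_j$ is the restriction of the distance of $X_j$, and the two spaces have the same completion. Since $\Phi$ is a Riemannian isometry, it extends to the completions.

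**II$_c$.** For $n=2$ the conductivity tensor determines both the conformal structure and the scalar function $\sqrt{\det\sigma}$. Both are therefore preserved by $\Phi$, whose domain is connected.

The Theorem is proved.

## References

[C] Calderón A.P., On an inverse boundary value problem, Seminar on Numerical Analysis and its Applications to Continuum Physics, Soc. Brasil. Mat., Rio de Janeiro, 1980.

[CFKU] Cârstea C.I., Feizmohammadi A., Krupchyk K., Uhlmann G., The anisotropic Calderón problem and its linearizations from local boundary measurements, arXiv:2612.32591.

[Ga] Gauduchon P., Structures de Weyl et théorèmes d'annulation sur une variété conforme autoduale, Ann. Scuola Norm. Sup. Pisa **18** (1991), 563–629.

[GK] Guillemin V., Kazhdan D., Some inverse spectral results for negatively curved $n$-manifolds, Proc. Symp. Pure Math. **36** (1980), 153–180.

[GLU] Greenleaf A., Lassas M., Uhlmann G., On nonuniqueness for Calderón's inverse problem, Math. Res. Lett. **10** (2003), 685–693.

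[GT] Guillarmou C., Tzou L., Calderón inverse problem with partial data on Riemann surfaces, Duke Math. J. **158** (2011), 83–120.

[HM] Henkin G., Michel V., Inverse conductivity problem on Riemann surfaces, arXiv:0804.3951.

[HN] Henkin G., Novikov R., On the reconstruction of conductivity of bordered two-dimensional surface in $\mathbb R^3$ from electrical currents measurements on its boundary, arXiv:1003.4897.

[HS] Henkin G., Santacesaria M., Gel'fand–Calderón's inverse problem for anisotropic conductivities on bordered surfaces in $\mathbb R^3$, arXiv:1006.0647.

[Hö] Hörmander L., Linear partial differential operators, Springer, 1963.

[LeU] Lee J., Uhlmann G., Determining anisotropic real-analytic conductivities by boundary measurements, Comm. Pure Appl. Math. **42** (1989), 1097–1112.

[LLS] Lassas M., Liimatainen T., Salo M., The Poisson embedding approach to the Calderón problem, Math. Ann. **377** (2020), 19–67.

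[LTU] Lassas M., Taylor M., Uhlmann G., The Dirichlet-to-Neumann map for complete Riemannian manifolds with boundary, Comm. Anal. Geom. **11** (2003), 207–221.

[LU] Lassas M., Uhlmann G., On determining a Riemannian manifold from the Dirichlet-to-Neumann map, Ann. Sci. École Norm. Sup. **34** (2001), 771–787.

[O1] OpenAI, Smooth anisotropic uniqueness in the Calderón problem from one boundary patch, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, Nonuniqueness for bounded measurable scalar conductivities in three dimensions, preprint, September 2026, github.com/openai/math.

[SU] Sylvester J., Uhlmann G., Inverse boundary value problems at the boundary – continuous dependence, Comm. Pure Appl. Math. **41** (1988), 197–219.
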